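\documentclass[runningheads]{llncs}
\usepackage{amssymb,amsmath,booktabs,fullpage}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\opt}{\mathsf{opt}}

\begin{document}

\title{Makespan Minimization with a Linear Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle
\pagestyle{plain}

\begin{abstract}
Mnich and Wiese proved that makespan minimization on identical machines is
fixed-parameter tractable in the largest processing time $p_{\max}$. Later work
lowered the parameter dependence to $p_{\max}^{O(d)}$ for $d$ distinct processing
times, which is $2^{O(p_{\max}\log p_{\max})}$ in the worst case.

\quad We give a deterministic algorithm with parameter dependence
$(2p_{\max}/d)^{O(d)}$, and hence $2^{O(p_{\max})}$, even if the numbers of jobs
and machines are encoded in binary. The bound extends to computing the optimal
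makespan on uniform machines with $O(p_{\max})$ distinct speeds. Our main tool is an
absorption lemma, which shows that schedules containing many different job sizes can
be rearranged almost freely without changing any load.

\quad The same lemma gives a $(1+\epsilon)$-approximation for identical machines in
time $2^{O(1/\epsilon)}$ times a polynomial. The best previous dependence on
$\epsilon$ was $2^{O((1/\epsilon)\log(1/\epsilon))}$.
\end{abstract}

\section{Introduction}

In the problem $P||C_{\max}$, we distribute $n$ jobs over $m$ identical machines so
that the largest load is as small as possible. The problem is strongly
$\mathsf{NP}$-hard, but its exponential cost can be confined to a single parameter.
For exact solutions, Mnich and Wiese~\cite{MW} showed that the largest (integral)
processing time $p_{\max}$ is such a parameter. For $(1+\epsilon)$-approximate
solutions, $1/\epsilon$ plays this role~\cite{AAWY}.

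In both settings the dependence on the parameter $k$ has come down from doubly
exponential to $2^{O(k\log k)}$. The fastest algorithms are dynamic programs that
record, for each job size, how many jobs a group of machines receives. An exact
algorithm has up to $k$ such counters with $O(\log k)$ bits each. An approximation
scheme has $O(k\log k)$ counters with $O(1)$ bits each. We show that in both cases
$O(k)$ bits suffice in total.

\subsection{Our Contributions}

In Section~\ref{sec:exact} we solve $P||C_{\max}$ in time
$(2p_{\max}/d)^{O(d)}\cdot(\log(n+m))^{O(1)}$, where $d$ is the number of distinct
processing times. The first factor is always $2^{O(p_{\max})}$. The algorithm
in~\cite{MW} rests on an optimal schedule in which each machine gets its
proportional share of each job size, up to $2^{O(p_{\max}\log p_{\max})}$ jobs. We
prove a balancing statement for groups of machines. For every $k$ there is an
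optimal schedule in which some $k$ machines get their proportional share up to an
error vector whose $i$-th largest entry is $O((p_{\max}/i)^7)$. There are few such
vectors, so we can halve the machines recursively. The reason behind this bound is
that large errors in many sizes require many jobs of many sizes. From these jobs we
build an absorber, which lets us correct the errors while keeping every load. We
then extend the algorithm to uniform machines, $Q||C_{\max}$, with few distinct
speeds.

In Section~\ref{sec:approx} we obtain an approximation scheme with parameter
dependence $2^{O(1/\epsilon)}$. Standard rounding leaves $\Theta(1/\epsilon)$ sizes
in each of $\log(1/\epsilon)$ dyadic ranges. We use the absorber to show that, after
guessing $O(1/\epsilon)$ bits, the number of sizes can be made to decrease
geometrically from one range to the next. Table~\ref{tab} compares our bounds with
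the earlier ones.

\begin{table}
\centering
\begin{tabular}{l@{\qquad}l@{\qquad}l@{\qquad}l}
\toprule
Problem & Parameters & Previous bound & New bound\\
\midrule
$P||C_{\max}$ & $p_{\max}$ & $2^{O(p_{\max}\log p_{\max})}$ \cite{JKPT,R}
 & $2^{O(p_{\max})}$\\
$P||C_{\max}$ & $p_{\max}$, $d$ & $p_{\max}^{O(d)}$ \cite{JKPT,R}
 & $(2p_{\max}/d)^{O(d)}$\\
$Q||C_{\max}$, $O(p_{\max})$ speeds & $p_{\max}$, $d$
 & $p_{\max}^{O(d)}$ \cite{JKPT,R} & $(2p_{\max}/d)^{O(d)}$\\
$P||C_{\max}$, ratio $1+\epsilon$ & $1/\epsilon$
 & $2^{O((1/\epsilon)\log(1/\epsilon))}$ \cite{J} & $2^{O(1/\epsilon)}$\\
\bottomrule
\end{tabular}
\medskip
\caption{Running times, up to a polynomial in the input length.}
\label{tab}
\end{table}

\subsection{Related Work}

\textbf{Exact Algorithms.} The running time in~\cite{MW} is doubly exponential in
$p_{\max}$. Knop and Kouteck\'y~\cite{KK} reduced the dependence to
$p_{\max}^{O(p_{\max}^2)}$. The closest work to ours is by Jansen, Kahler, Pirotton
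and Tutas~\cite{JKPT} and by Rohwedder~\cite{R}, who achieve $p_{\max}^{O(d)}$, the
latter for arbitrary uniform machines; see~\cite{JKZ} for earlier bounds of this
form on identical machines. Our bound agrees with theirs when
$d\le p_{\max}^{1-\Omega(1)}$. It is better when $d=p_{\max}^{1-o(1)}$, which is the
range that determines the worst case. For the parameter $d$ alone, Goemans and
Rothvoss~\cite{GR} gave an $\mathsf{XP}$ algorithm and Koana and Kumabe~\cite{KoKu}
a fixed-parameter algorithm. Jansen, Ohnesorge and Schumacher~\cite{JOS} improved
its dependence to $2^{2^{O(d)}}$.

\medskip\noindent
\textbf{Approximation Schemes and Lower Bounds.} The scheme of Hochbaum and
Shmoys~\cite{HS} was accelerated many times~\cite{AAWY,JKV,JR,BDJR}, most recently
by Jansen~\cite{J}, whose bound also holds for uniform machines. The reductions of
Chen, Jansen and Zhang~\cite{CJZ} exclude a dependence $2^{O(k^{1-\gamma})}$ for
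$k=p_{\max}$ or $k=1/\epsilon$ and any $\gamma>0$. They were stated under the
Exponential Time Hypothesis, a refutation of which was recently
announced~\cite{ETH}. However, they only need that 3-SAT on formulas of size $s$ has
no $2^{O(s^{1-\gamma})}$-time algorithm for any $\gamma>0$; see~\cite{J}.

\medskip\noindent
\textbf{Techniques.} Our dynamic program follows the halving scheme of Jansen and
Rohwedder~\cite{JR}. Rohwedder~\cite{R} fixes loads modulo one frequent job size and
uses jobs of that size to close the gaps. Our absorber develops this idea for many
sizes, each of which may be rare. Arithmetic structure in dense sets was used for
subset sum and knapsack in~\cite{GM,CLMZ}, and absorption is a standard method in
extremal combinatorics~\cite{RRS}. Lemma~\ref{lem:undo} applies iterated
rounding~\cite{BF} to a slot relaxation like that of Buchem et al.~\cite{BRVW}.

\section{Minimizing the Makespan}\label{sec:exact}

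We refer to processing times as \emph{sizes}. In this section they are positive
integers bounded by an integer $\Delta$, and $p_1,\dots,p_d$ are the distinct sizes,
so $d\le\Delta$. We identify a set of jobs with its vector of multiplicities in
$\Z_{\ge0}^d$, and write $\n$ for the vector of the whole instance. For $x\in\R^d$
let
\[
 \|x\|=\sum_{j=1}^d p_j|x_j|,\qquad
 \Phi(x)=\sum_{j=1}^d|x_j|^{\theta},\qquad\text{where }\theta=\frac1{30}.
\]
Thus $\|x\|$ is the total size of a job set $x$. We use $\Phi$ to measure errors. It
satisfies $\Phi(x+y)\le\Phi(x)+\Phi(y)$ and $\Phi(\alpha x)=|\alpha|^\theta\Phi(x)$.
All constants hidden in $O$-notation are absolute.

We first construct the absorber, then use it to split an optimal schedule with error
$\Phi=O(\Delta)$, and finally search over such splits.

\subsection{Absorbing Jobs}

We need two classical results.

\begin{theorem}[Erd\H{o}s and Graham~\cite{EG}]\label{thm:EG}
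Let $D\subseteq\{1,\dots,M\}$ be nonempty. Every multiple of $\gcd(D)$ that is at
least $2M^2/|D|$ is a sum of elements of $D$, with repetitions allowed.
\end{theorem}

\begin{theorem}[M.~Hall~\cite{H}]\label{thm:Hall}
If the sum of the integers $\beta_0,\dots,\beta_{R-1}$ is divisible by $R$, then
there are permutations $\sigma,\pi$ of $\{0,\dots,R-1\}$ with
$\beta_i\equiv\sigma(i)+\pi(i)\pmod R$ for all $i$.
\end{theorem}

We also use that any $g$ integers have a nonempty subset whose sum is divisible by
$g$. A \emph{bundle} is a set of jobs that we schedule together; its size is their
total size.

An \emph{$(h,U)$-reserve} $Z$ consists of $U$ jobs of each of $h$ distinct sizes.
Whenever we consider such a reserve, we write $q=\Delta/h\ge1$. Call a number
\emph{popular} if it is the sum of at least $h^2/(4\Delta)$ ordered pairs of sizes
of $Z$. Sums that are not popular account for at most $h^2/2$ pairs, and each sum
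accounts for at most $h$ pairs. Hence at least $h/2$ sums are popular. Let $D$ be
the set of popular sums that are at least $h/4$, so that $|D|\ge h/4$. The
\emph{modulus} of $Z$ is
\[
 g=\gcd(D)\le 2\Delta/|D|\le 8q .
\]

Suppose that each machine has a target load. In a partial schedule, the \emph{gap}
of a machine is its target minus the total size assigned to it.

\begin{lemma}\label{lem:absorb}
There is a positive integer constant $c$ with the following property. Consider $r$
machines with target loads, and a set of jobs whose total size is the sum of the
targets. Suppose that the jobs contain an $(h,U)$-reserve $Z$ with modulus $g$ and
\begin{equation}\label{eq:reserve}
 hU\ge c\,q^5\bigl(r+\sqrt\Delta\bigr).
\end{equation}
Then a partial schedule extends to a schedule that meets all targets exactly,
provided that
\begin{enumerate}
\item[(i)] it uses at most $hU/(16q)$ jobs of $Z$, and
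\item[(ii)] each gap is zero, or is a multiple of $g$ and at least $cq^2\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We discard the machines with gap zero. Some machine remains, by~(i). Let
$B=\lceil\sqrt{32q\Delta}\,\rceil$ and $W=gB^2$, so that
$32gq\Delta\le W=O(q^2\Delta)$. For large $c$, each gap is at least $8W$. Let $R$ be
the least multiple of $B$ with $R\ge r$. Then $R=O(q(r+\sqrt\Delta))$.

\emph{Building the absorber.} From the unscheduled jobs of $Z$ we form $16R$
disjoint bundles. For each $i\in\{0,\dots,R-1\}$ we want
\begin{itemize}
\item two \emph{low} bundles of size $W+g\cdot(i\bmod B)$,
\item two \emph{high} bundles of size $W+gB\cdot(i\bmod B)$, and
\item twelve \emph{plain} bundles of size $W$.
\end{itemize}
Each of these sizes is a multiple of $g$ in $[W,2W)$, and
$W\ge32q\Delta\ge2(2\Delta)^2/|D|$. By Theorem~\ref{thm:EG} it is a sum of elements
of $D$, and the sum has at most $8W/h=O(q^3)$ terms. We realize the terms one after
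another, each by a pair of unused jobs of $Z$. Altogether this takes
$O(q^4(r+\sqrt\Delta))$ jobs, which is at most $hU/(32q)$ for large $c$. With~(i),
at most $3hU/(32q)$ jobs of $Z$ are ever in use. For each $s\in D$, the reserve
contains at least $\lfloor hU/(8q)\rfloor>3hU/(32q)$ disjoint pairs of total
size~$s$. So a suitable unused pair always exists.

\emph{Placing the other jobs.} A gap $f$ can be cut into any number of
\emph{compartments} between $1$ and $\lfloor f/(8W)\rfloor\ge f/(16W)$, each having
a size that is a multiple of $g$ and at least $8W$. The gaps sum to the total size
of the unscheduled jobs, which is at least $16RW$. As $R\ge r$, we can cut the gaps
into exactly $R$ compartments.

The unscheduled jobs outside the absorber have a total size divisible by $g$. We can
therefore partition them into bundles of at most $g$ jobs whose sizes are divisible
by $g$. These sizes are at most $g\Delta\le W$. We put these bundles one by one into
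a compartment with free space at least $9W$. There always is one, as the total free
space never drops below $16RW$. In the end, compartment $i$ has free space
$g\beta_i\ge8W$ for an integer $\beta_i$, and only the absorber is unscheduled.

\emph{Closing the gaps.} Since $2\sum_{i<R}(i\bmod B)=R(B-1)$, we have
\[
 \sum_i\beta_i=16RB^2+R(B-1)+BR(B-1)\equiv0\pmod R .
\]
Take $\sigma,\pi$ from Theorem~\ref{thm:Hall}, and give compartment $i$ low bundles
with indices $\sigma(i)$ and $\pi(i)$. This uses each low bundle once. Because $B$
divides $R$, the free space becomes $gB\beta_i'$ for an integer $\beta_i'$. Now
$\sum_i\beta'_i=14RB+R(B-1)$ is again divisible by $R$, so we can distribute the
high bundles in the same way. Then every free space is a multiple of $gB^2=W$. It is
nonnegative, since four bundles have total size less than $8W$. The plain bundles
fill what is left exactly.\qed
\end{proof}

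\subsection{Splitting a Schedule}

For $1\le i\le d$ let $U_i=\lceil2^{10}(c+8)(\Delta/i)^6\rceil$. An
$(h,U_h)$-reserve satisfies~\eqref{eq:reserve} for all $r\le2\Delta$. For a job set
$v$, let $h(v)$ be the largest $h$ such that $v$ contains an $(h,U_h)$-reserve, and
let $h(v)=0$ if there is none. With this choice, a rough bound on the total size of
an error gives a good bound on $\Phi$.

\begin{lemma}\label{lem:phi}
Let $v$ be a job set, let $h=h(v)$, and let $e\in\R^d$ satisfy $|e_j|\le v_j$ for
all $j$. If $h=0$, or if $\|e\|=O((\Delta/h)^5\Delta^2)$, then $\Phi(e)=O(\Delta)$.
\end{lemma}

\begin{proof}
Let $e_i^*$ be the $i$-th largest of the numbers $|e_j|$. For $i>h$ we have
$e_i^*<U_i$, by the maximality of $h$. For $i\le h$ we use that $i$ distinct sizes
sum to at least $i^2/2$, which gives $e_i^*\le2\|e\|/i^2$. In both cases
$e_i^*=O((\Delta/i)^7)$. As $7\theta\le1/2$, we get
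$\Phi(e)=O(\sum_{i\le\Delta}\sqrt{\Delta/i})=O(\Delta)$.\qed
\end{proof}

\begin{lemma}\label{lem:core}
Consider a schedule of a job set $v$ on $r\le2\Delta$ machines, and take its loads
as targets. Let $Z$ be an $(h,U_h)$-reserve in $v$. By removing jobs we can obtain a
partial schedule that satisfies (i) and (ii), and whose jobs together with $Z$ have
total size $O(q^5\Delta^2)$.
\end{lemma}

\begin{proof}
A machine with load less than $(c+8)q^2\Delta$ keeps all its jobs. Every other
machine keeps a minimal subset of its jobs whose size is congruent to its load
modulo $g$. This subset has fewer than $g\le8q$ jobs, so (ii) holds. The jobs that
are kept have total size at most $2(c+8)q^2\Delta^2$. Any $a$ jobs of $Z$ have total
size at least $a^2/(2U_h)$, since the $i$-th smallest has size at least $i/U_h$. The
number $a$ of jobs kept from $Z$ therefore satisfies
\[
 a^2\le4(c+8)q^2\Delta^2U_h\le\bigl(hU_h/(16q)\bigr)^2,
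\]
which is (i). Finally, $\|Z\|\le hU_h\Delta=O(q^5\Delta^2)$.\qed
\end{proof}

We can now move almost any prescribed set of jobs to a prescribed set of machines,
as long as the total sizes agree.

\begin{lemma}\label{lem:move}
Consider a schedule of a job set $v$ on $r\le2\Delta$ machines. Let $S$ be a set of
these machines with total load $L$, and let $t\in\R^d$ satisfy $0\le t\le v$ and
$\bigl|\|t\|-L\bigr|\le2\Delta^2$. Then there is a schedule of $v$ with the same
loads in which $S$ receives a job set $x$ with $\Phi(x-t)=O(\Delta)$.
\end{lemma}

\begin{proof}
Every schedule satisfies $|x_j-t_j|\le v_j$ for all $j$. Let $h=h(v)$. If $h=0$, the
given schedule works by Lemma~\ref{lem:phi}. Otherwise, it suffices to achieve
$\|x-t\|=O(q^5\Delta^2)$.

Fix an $(h,U_h)$-reserve $Z$ in $v$ and take the partial schedule of
Lemma~\ref{lem:core}. Let $w$ be the set of unscheduled jobs outside $Z$, and define
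$w'\le w$ by $w'_j=\min\{\lfloor t_j\rfloor,w_j\}$. Then
\[
 \|t\|-\|w'\|\le d\Delta+\|v-w\|=O(q^5\Delta^2).
\]
Suppose that at least $g$ jobs of $w'$ are unscheduled and that some machine of $S$
has a gap of at least $cq^2\Delta+g\Delta$. Then we give this machine a nonempty
bundle of at most $g$ of these jobs whose size is divisible by $g$. This preserves
(i) and (ii). We repeat the step as long as possible, and then complete the schedule
by Lemma~\ref{lem:absorb}.

Let $u$ be the set of jobs placed in the repeated step. When it stops, either
$\|u\|\ge\|w'\|-g\Delta$, or the gaps in $S$ sum to $O(q^2\Delta^2)$. In the first
case $\|u\|\ge\|t\|-O(q^5\Delta^2)$, and in the second $\|u\|\ge L-O(q^5\Delta^2)$.
Since $u\le t$ and $u\le x$, and since $\|t\|$ and $L$ differ by at most
$2\Delta^2$, we obtain
\[
 \|x-t\|\le\|x-u\|+\|t-u\|=L+\|t\|-2\|u\|=O(q^5\Delta^2).
\]
\qed
\end{proof}

To pass from $2\Delta$ machines to any number, consider a schedule of a job set $x$
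on $k$ machines in which machine $i$ holds $x^{(i)}$. For $1\le k'<k$, the polytope
\begin{equation}\label{eq:LP}
 \Bigl\{\lambda\in[0,1]^k:\ \sum_i\lambda_i=k',\quad
 \sum_i\lambda_ix^{(i)}=\frac{k'}{k}\,x\Bigr\}
\end{equation}
contains the vector with all entries $k'/k$. It has $d+1$ equations, so it has a
vertex with at most $d+1$ fractional entries. We call a schedule \emph{even} if any
two loads differ by at most $\Delta$.

\begin{lemma}\label{lem:split}
For every even schedule of $x$ on $k$ machines and every $1\le k'<k$, there is a
schedule of $x$ with the same loads in which some $k'$ machines receive a job set
$x'$ with $\Phi(x'-\frac{k'}kx)=O(\Delta)$.
\end{lemma}

\begin{proof}
Let $\lambda$ be a vertex of~\eqref{eq:LP} and $F=\{i:0<\lambda_i<1\}$, so that
$|F|\le d+1\le2\Delta$. The number $s=\sum_{i\in F}\lambda_i$ is an integer. Choose
any $S\subseteq F$ with $|S|=s$, and let $t=\sum_{i\in F}\lambda_ix^{(i)}$. If
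$L_{\min}$ is the smallest load, then both $\|t\|$ and the total load of $S$ lie in
$[sL_{\min},s(L_{\min}+\Delta)]$. Hence we can apply Lemma~\ref{lem:move} to the
machines of $F$. We select $S$ and all machines with $\lambda_i=1$. Their job set
differs from $\frac{k'}kx$ exactly as the job set of $S$ differs from $t$.\qed
\end{proof}

\subsection{The Dynamic Program}

For a rational vector $z$ and an integer $M\ge d$, define
\[
 N(z,M)=\Bigl\{x\in\Z_{\ge0}^d:\
 \sum_j\bigl\lfloor|x_j-z_j|^\theta\bigr\rfloor\le M\Bigr\}.
\]
This set contains every job set $x$ with $\Phi(x-z)\le M$.

\begin{lemma}\label{lem:count}
The set $N(z,M)$ has $(2M/d)^{O(d)}$ elements, and it can be listed with that many
arithmetic operations.
\end{lemma}

\begin{proof}
There are $\binom{M+d}{d}\le(2eM/d)^d$ choices for the numbers
$a_j=\lfloor|x_j-z_j|^\theta\rfloor$. For each choice, $x_j$ lies in an explicit
range of at most $3(a_j+1)^{30}$ integers. By the inequality of arithmetic and
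geometric means, $\prod_j(a_j+1)\le(2M/d)^d$.\qed
\end{proof}

We state the dynamic program in a form that we can reuse in
Section~\ref{sec:approx}. A family of schedules is \emph{$M$-splittable} if each
member, with job set $x$ and $k\ge2$ machines, can be rearranged without changing
any load into two members, on $k'=\lfloor k/2\rfloor$ and $\lceil k/2\rceil$
machines, such that the job set $x'$ of the first satisfies
$\Phi(x'-\frac{k'}kx)\le M$.

\begin{lemma}\label{lem:DP}
Let $M\ge d$, and suppose that an $M$-splittable family contains a schedule of $\n$
on $m$ machines with makespan $T$. Given $M$, we can find a schedule with makespan
at most $T$ using $(2M/d)^{O(d)}\log(2m)$ arithmetic operations.
\end{lemma}

\begin{proof}
Fix an integer $\Gamma$ with $(2/3)^\theta\Gamma+1\le\Gamma$. We have a cell
$C(k,x)$ for each positive $k$ of the form $\lfloor m/2^s\rfloor$ or
$\lceil m/2^s\rceil$ and each $x\in N(\frac km\n,\Gamma M)$. We set $C(1,x)=\|x\|$,
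and for $k\ge2$
\[
 C(k,x)=\min_{x'+x''=x}\ \max\bigl\{C(\lfloor k/2\rfloor,x'),\
 C(\lceil k/2\rceil,x'')\bigr\}.
\]
The minimum ranges over existing cells and is $\infty$ if there are none. The
running time follows from Lemma~\ref{lem:count}. Each finite value $C(k,x)$ is the
makespan of a schedule of $x$ on $k$ machines. To output the schedule for $C(m,\n)$,
we follow the minimizers in order of decreasing $k$ and count how often each cell is
used. This gives a list of single-machine job sets with multiplicities.

Suppose that $\Phi(x-\frac km\n)\le\Gamma M$ and that the family contains a schedule
of $x$ on $k$ machines with makespan at most $T$. We show by induction on $k$ that
$C(k,x)\le T$. This is clear for $k=1$. For $k\ge2$, split the schedule. Let $y$ be
the job set of either part and $\ell\le2k/3$ its number of machines. The errors of
the two parts are negatives of each other, so $\Phi(y-\frac\ell kx)\le M$. Therefore
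\[
 \Phi\Bigl(y-\frac\ell m\n\Bigr)\le\Phi\Bigl(y-\frac\ell kx\Bigr)
 +\Bigl(\frac\ell k\Bigr)^{\theta}\Phi\Bigl(x-\frac km\n\Bigr)\le\Gamma M ,
\]
and the induction hypothesis applies to both parts. In particular,
$C(m,\n)\le T$.\qed
\end{proof}

\begin{theorem}\label{thm:main}
Instances of $P||C_{\max}$ with $n$ jobs of $d$ distinct sizes, given by their
multiplicities, and $m$ machines can be solved deterministically in time
\[
 (2p_{\max}/d)^{O(d)}\cdot(\log(n+m))^{O(1)}\ \le\
 2^{O(p_{\max})}\cdot(\log(n+m))^{O(1)} .
\]
\end{theorem}

\begin{proof}
Let $\Delta=p_{\max}$. If a schedule is not even, we move a job from a most loaded
to a least loaded machine. This does not increase the makespan, and it decreases the
sum of the squared loads. Hence some optimal schedule is even. By
Lemma~\ref{lem:split}, the even schedules form an $O(\Delta)$-splittable family, and
we apply Lemma~\ref{lem:DP}. Since $2\Delta\le(2\Delta/d)^d\le e^{2\Delta/e}$,
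factors polynomial in $\Delta$ are absorbed and the second bound follows.\qed
\end{proof}

The move in this proof neither decreases the minimum load nor increases
$\sum_if(L_i)$, where $L_i$ are the loads and $f$ is convex. With the corresponding
recurrence, the algorithm therefore also maximizes the minimum load, and minimizes
$\sum_if(L_i)$ for any efficiently computable convex $f$.

\subsection{Uniform Machines with Few Speeds}

In $Q||C_{\max}$, a machine with speed $s$ and load $L$ finishes at time $L/s$.
Suppose that there are $\tau$ distinct speeds, with $m_i$ machines of the $i$-th
speed, and let $\Delta=p_{\max}+\tau$. The optimal makespan is an integer divided by
one of the speeds. By binary search for each speed, it suffices to decide whether
the jobs fit into given integral capacities, one per speed. We reject if the total
size exceeds the total capacity. Otherwise we add jobs of size one until the two are
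equal. Now all machines must be filled exactly.

Let $\mathcal M_s$ consist of $\lfloor m_i/2^s\rfloor$ machines of the $i$-th speed
for each $i$, and let $V_s$ be its total capacity. Then $\mathcal M_s$ consists of
two copies of $\mathcal M_{s+1}$ and a set $Y_s$ of at most $\tau$ further machines.
A job set $x$ is \emph{$s$-feasible} if some of its jobs fill $\mathcal M_s$
exactly. We put its other jobs on a \emph{spare} machine, whose load is $\|x\|-V_s$.

The machines of $Y_s$ may hold too many jobs to enumerate, so we enumerate a
certificate instead. Given at most $2\Delta$ targets with sum $L$, call a job set
$y$ a \emph{seed} if
\begin{itemize}
\item $y$ has a schedule that meets all targets exactly, or
\item $\|y\|\le L$, the set $y$ contains an $(h,U_h)$-reserve for some $h$, and some
jobs of $y$ form a partial schedule satisfying (i) and (ii) for this reserve.
\end{itemize}
By Lemma~\ref{lem:absorb}, a seed together with \emph{any} jobs of total size
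$L-\|y\|$ can meet the targets. Conversely, every job set $v$ that can meet the
targets contains a seed $y$ with $\Phi(y)=O(\Delta)$. Indeed, take $y=v$ if
$h(v)=0$. Otherwise, take the reserve and the jobs kept in Lemma~\ref{lem:core} for
$h=h(v)$. In both cases Lemma~\ref{lem:phi} bounds $\Phi(y)$.

We can test whether $y\in N(0,O(\Delta))$ is a seed in $(2\Delta/d)^{O(d)}$
operations. We try each of the $2^d$ sets of sizes for the reserve, where the empty
set stands for the first alternative. Then we compute, machine by machine, all
vectors $u\le y$ that can be placed with the permitted gaps, and check (i) at the
end. All these vectors lie in $N(0,O(\Delta))$.

\begin{theorem}\label{thm:uniform}
For instances $I$ of $Q||C_{\max}$ with $d$ distinct sizes and $\tau$ distinct
speeds, the optimal makespan can be computed in time
$(2(p_{\max}+\tau)/d)^{O(d)}\cdot|I|^{O(1)}$, even if all multiplicities are encoded
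in binary.
\end{theorem}

\begin{proof}
Let $\Gamma$ be a large constant. In stage $s$ we mark some vectors of
$N(\n/2^s,\Gamma\Delta)$. We begin with the least $s$ for which $\mathcal M_s$ is
empty, and mark all of them. For smaller $s$, we mark $x$ if $\|x\|\ge V_s$ and
$x=x'+x''+y$, where $x',x''$ were marked in stage $s+1$ and
$y\in N(0,\Gamma\Delta)$ is a seed for $Y_s$ together with the spare machine of $x$.
We accept if $\n$ is marked in stage $0$. The running time follows from
Lemma~\ref{lem:count}.

By induction, each vector marked in stage $s$ is $s$-feasible: the spare jobs of
$x'$ and $x''$ have exactly the total size needed to complete the seed.

Conversely, let $x$ be $s$-feasible with $\Phi(x-\n/2^s)\le\Gamma\Delta$. We show by
downward induction on $s$ that $x$ is marked. Fix a schedule, and let $v$ be the
jobs on $Y_s$ and on the spare machine. Choose a seed $y\le v$ with
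$\Phi(y)=O(\Delta)$. The other machines form pairs of equal load, with job sets
$u^{(i)}$ and $w^{(i)}$. As in~\eqref{eq:LP}, the system
\[
 \sum_i\bigl(\lambda_iu^{(i)}+(1-\lambda_i)w^{(i)}\bigr)=\frac{x-v}2,\qquad
 0\le\lambda_i\le1,
\]
has a solution with at most $d$ fractional entries. We apply Lemma~\ref{lem:move} to
the machines of the fractional pairs. Here $S$ contains one machine from each such
pair and $t$ is the contribution of these pairs to the sum, so $\|t\|$ equals the
load of $S$. Dividing the other pairs according to $\lambda$, we obtain two exactly
filled copies of $\mathcal M_{s+1}$. We share $v-y$ between their spare machines, as
equally as possible in each coordinate. This gives $(s+1)$-feasible job sets
$x',x''$ with $x=x'+x''+y$ and $\Phi(x'-x/2),\Phi(x''-x/2)=O(\Delta)$. For large
$\Gamma$,
\[
 \Phi(x'-\n/2^{s+1})\le2^{-\theta}\Gamma\Delta+O(\Delta)\le\Gamma\Delta ,
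\]
and likewise for $x''$. So both are marked, and hence so is $x$.\qed
\end{proof}

\section{Approximating the Makespan}\label{sec:approx}

We return to identical machines and now allow arbitrary processing times. We first
reduce the number of sizes within one dyadic range. Then we combine the ranges and
apply Lemma~\ref{lem:DP}.

\subsection{Reducing the Number of Sizes}

Consider jobs with integer sizes in $(\Delta/2,\Delta]$, and an integer $b\ge1$. A
\emph{$b$-coarsening} is a partition of $\{1,\dots,\Delta\}$ into at most
$14\Delta/b$ intervals of at most $b$ integers each. The \emph{coarse size} of a job
is the average size of all jobs in its interval, rounded down. It again lies in
$(\Delta/2,\Delta]$. The next two lemmas pass to coarse sizes and back. Their
additive errors do not depend on the number of jobs on a machine.

\begin{lemma}\label{lem:coarse}
Let $K=7cb^6$ and suppose that $K^2\le\Delta$. For every schedule with loads $L_i$
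there are a $b$-coarsening and a schedule whose loads, in coarse sizes, are at most
$L_i+K^2b$.
\end{lemma}

\begin{proof}
Let $h=\lceil\Delta/b\rceil$, so that $q=\Delta/h\le b$. We first find a set $H$ of
at most $2h$ sizes and a set $F$ of machines such that
\begin{enumerate}
\item[(a)] each machine outside $F$ has at most $K^2$ jobs with sizes outside $H$;
\item[(b)] if $F\ne\emptyset$, then each machine of $F$ has at least $K$ jobs, and
the jobs on $F$ contain an $(h,U')$-reserve with sizes in $H$, where
$|F|\le6U'\Delta/K$.
\end{enumerate}
For each $U\in\{K,2K,4K,\dots\}$ we grow a set $F_U$ of machines, starting from the
empty set. Let $H_U$ be the current set of sizes with at least $U$ jobs on $F_U$.
While some machine outside $F_U$ has at least $K$ jobs with sizes outside $H_U$, we
add it to $F_U$. Count the jobs on $F_U$, but at most $2U$ of each size. As
$K\le U$, each step raises this count by at least $K$. Hence in the end
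$|F_U|\le2U\Delta/K$. For large $U$ the set $H_U$ is empty, so there is a smallest
$U$ with $|H_U|<h$.

If $U>K$, then the jobs on $F_{U/2}$ contain an $(h,U/2)$-reserve. We take
$F=F_U\cup F_{U/2}$ and $U'=U/2$, and let $H$ consist of $H_U$ and the sizes of the
reserve.

If $U=K$, let $F'$ be the set of machines with at least $K^2$ jobs of sizes outside
$H_K$. Then $F'\subseteq F_K$, and $F_K$ holds at most $K\Delta$ such jobs. Hence
$|F'|\le\Delta/K$. If at least $h$ sizes occur on $F'$, we take $F=F'$ and $U'=1$,
and obtain $H$ by adding $h$ of these sizes to $H_K$. Otherwise, we add all of them
and take $F=\emptyset$. In every case (a) and (b) hold.

Now cut $\{1,\dots,\Delta\}$ into $h$ blocks of at most $b$ consecutive integers.
Within each block, permute the jobs with sizes outside $H$ among their positions in
the schedule so that $F$ gets the smallest ones. The largest size among those that
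$F$ gets, if any, is the \emph{threshold} of the block. Cut the blocks further so
that each threshold and each element of $H$ forms its own interval. This gives at
most $7h\le14\Delta/b$ intervals, so it is a $b$-coarsening. Each remaining interval
has either all or none of its jobs on $F$. We pass to coarse sizes.

On a machine outside $F$, at most $K^2$ positions have changed their size, each by
less than $b$. If $F\neq\emptyset$, then the total size on $F$ has not increased,
and the reserve is unchanged. It satisfies~\eqref{eq:reserve}, because
$\sqrt\Delta\le\Delta/K$ and so
\[
 cq^5\bigl(|F|+\sqrt\Delta\bigr)\le cb^5\cdot7U'\Delta/K=U'\Delta/b\le hU' .
\]
For $i\in F$ we have $L_i\ge K\Delta/2\ge cq^2\Delta$. As its target we take $L_i$,
rounded up to a multiple of the modulus $g\le8b\le K^2b$. We add dummy jobs of size
one until the total size equals the sum of the targets. Lemma~\ref{lem:absorb},
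applied to the empty partial schedule, gives the required schedule on $F$.\qed
\end{proof}

\begin{lemma}\label{lem:undo}
Given any $b$-coarsening and a schedule with loads $L_i$ in coarse sizes, we can
compute in polynomial time a schedule whose loads, in the original sizes, are at
most $(1+2/\Delta)L_i+b^2$.
\end{lemma}

\begin{proof}
Regard each position in the schedule as a \emph{slot} for a job from the same
interval. Let $n_p$ be the number of jobs of size $p$. For each slot $s$ and each
size $p$ in its interval we have a variable $y_{s,p}\ge0$, subject to
\begin{equation}\label{eq:slots}
 \sum_py_{s,p}=1\quad\text{for each }s,\qquad
 \sum_sy_{s,p}=n_p\quad\text{for each }p .
\end{equation}
The load of a machine is the sum of $p\,y_{s,p}$ over its slots $s$ and all $p$.
Initially, we fill each slot with the sizes of its interval in proportion to the
numbers $n_p$. A slot then holds less than its coarse size plus one, so the loads
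are at most $(1+2/\Delta)L_i$.

Suppose that $f>0$ variables are fractional, and view them as the edges of a
bipartite graph on slots and sizes. By~\eqref{eq:slots}, no vertex has degree one. A
component with $f'>0$ edges thus contains a cycle, at most $f'/2$ slots, and at most
$b$ sizes. The kernel of its incidence matrix has dimension at least
$\max\{1,f'/2-b+1\}\ge f'/(2b)$. So the changes to the fractional variables that
preserve~\eqref{eq:slots} form a space of dimension at least $f/(2b)$.

Fewer than $f/(2b)$ machines have more than $2b$ fractional variables. We fix their
loads and all integral variables, and move to a vertex of the resulting polytope. By
the dimension count, another variable becomes integral. We repeat this until all are
integral. A machine keeps its initial load until it has at most $2b$ fractional
variables. These belong to at most $b$ slots, so afterwards its load changes by at
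most $b^2$ in total.\qed
\end{proof}

\subsection{The Approximation Scheme}

\begin{theorem}\label{thm:eptas}
There is a deterministic algorithm that, given an instance $I$ of $P||C_{\max}$ with
explicitly listed jobs and $\epsilon\in(0,1]$, computes a schedule with makespan at
most $(1+\epsilon)\opt$ in time $2^{O(1/\epsilon)}\cdot|I|^{O(1)}$.
\end{theorem}

\begin{proof}
We may assume $m\le n$. Let $\Delta=\Theta(1/\epsilon)$ be a sufficiently large
power of two. Let $T_0$ be the maximum of $p_{\max}$ and the average load, so that
$T_0\le\opt\le2T_0$. We run the following procedure for each $T=(1+i/\Delta)T_0$
with $0\le i\le\Delta$, and return the best schedule found. For the analysis,
consider a value with $\opt\le T\le(1+1/\Delta)\opt$, and scale so that $T=1$.

We set aside the jobs of size at most $1/\Delta$. For $0\le\ell<\log_2\Delta$,
\emph{level} $\ell$ consists of the jobs with sizes in $(2^{-\ell-1},2^{-\ell}]$. We
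round these sizes up to multiples of the unit $2^{-\ell}/\Delta$, which increases
each load by a factor of at most $1+2/\Delta$. Measured in this unit, they are
integers in $(\Delta/2,\Delta]$.

Let $b_\ell=\lceil2^{\ell/26}\rceil$. We try all ways of choosing a
$b_\ell$-coarsening for each level $\ell$. A coarsening is determined by at most
$14\Delta/b_\ell$ cut points, so the logarithm of the number of choices is
\[
 O\Bigl(\sum_\ell\frac{\Delta}{b_\ell}\log(2b_\ell)\Bigr)=O(\Delta).
\]
Since $b_\ell^{12}=O(\Delta^{12/26})$, Lemma~\ref{lem:coarse} applies to every level
for large $\Delta$. We apply it to each level of an optimal schedule separately.
Level $\ell$ adds $O(b_\ell^{13})=O(2^{\ell/2})$ units to each load, which amounts
to $O(2^{-\ell/2}/\Delta)$. Hence for one of our choices the coarse instance has a
schedule with makespan $1+O(1/\Delta)\le2$.

The coarse instance has $d_\ell\le14\Delta/b_\ell$ distinct sizes on level $\ell$,
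and $d=O(\Delta)$ in total. We claim that the schedules of its job subsets with
makespan at most $2$ form an $O(\Delta)$-splittable family. Given such a schedule,
take a vertex of~\eqref{eq:LP} and round its fractional entries to $0$ or $1$,
keeping their sum. Let $e$ be the resulting error vector and $e^{(\ell)}$ its part
on level $\ell$. At most $d+1$ machines were rounded, and each has at most
$2^{\ell+2}$ jobs of level $\ell$. So the absolute values of the entries of
$e^{(\ell)}$ sum to $O(2^\ell\Delta)$. By concavity,
\[
 \Phi(e)=\sum_\ell\Phi(e^{(\ell)})
 \le\sum_\ell d_\ell^{1-\theta}\cdot O\bigl((2^\ell\Delta)^\theta\bigr)
 =O(\Delta)\sum_\ell2^{-\ell/260}=O(\Delta),
\]
as claimed.

Lemmas~\ref{lem:count} and~\ref{lem:DP} make no use of the bound on the sizes. Hence
we can run the dynamic program with $M=O(\Delta)$ for each choice of coarsenings, in
$2^{O(\Delta)}\log(2m)$ operations. For the right choice it returns a coarse
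schedule with makespan $1+O(1/\Delta)$. We convert each level by
Lemma~\ref{lem:undo}. This costs a factor $1+2/\Delta$ and an additive term
$\sum_\ell b_\ell^22^{-\ell}/\Delta=O(1/\Delta)$. Finally, we restore the true sizes
and add each job that was set aside to a currently least loaded machine. That
machine has load at most $1$, so the makespan remains $1+O(1/\Delta)$.\qed
\end{proof}

\section{Discussion and Future Directions}

We removed the logarithmic factor from the exponent for both exact and approximate
makespan minimization on identical machines. The constants in our exponents are
large, and we made no attempt to optimize them.

We do not prove that a linear exponent is optimal. The conditional lower
bounds~\cite{CJZ,J} leave room for $2^{o(p_{\max})}$ and $2^{o(1/\epsilon)}$, and it
is natural to ask whether the methods behind~\cite{ETH} can reach these bounds. For
uniform machines, Theorem~\ref{thm:uniform} gives $2^{O(p_{\max})}$ when there are
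$O(p_{\max})$ speeds, and we do not know whether this restriction can be dropped.
Finally, a schedule with makespan at most $\opt+\epsilon p_{\max}$ can be found with
parameter dependence $2^{2^{O(1/\epsilon)}}$~\cite{JOS}. Lowering this to
$2^{O(1/\epsilon)}$ would give a common generalization of Theorem~\ref{thm:eptas}
and of our $2^{O(p_{\max})}$ bound for explicitly listed jobs.

\end{document}
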